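\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\FF{\mathbb F}\def\TT{\mathbb T}
\def\fq{\mathfrak q}\def\fg{\mathfrak g}\def\fn{\mathfrak n}\def\fh{\mathfrak h}
\def\fm{\mathfrak m}\def\fS{\mathfrak S}
\def\sO{\mathcal O}\def\sA{\mathcal A}\def\sB{\mathcal B}
\def\bsi{{\boldsymbol i}}\def\bsj{{\boldsymbol j}}\def\bsa{{\boldsymbol a}}
\def\la{\lambda}\def\om{\omega}\def\Ga{\Gamma}\def\up{\upsilon}
\def\sfs{\mathsf s}\def\GapP{\mathsf{GapP}}
\def\End{\operatorname{End}}\def\Hom{\operatorname{Hom}}
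\def\ch{\operatorname{ch}}\def\rk{\operatorname{rk}}\def\inv{\operatorname{inv}}

\begin{document}

\title[An obstruction to Kazhdan--Lusztig theory for $\fq(n)$]{An obstruction to Kazhdan--Lusztig theory\\ for the queer Lie superalgebras $\fq(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a directed graph with two marked edges we attach a Verma module and a simple module for $\fq(n)$, and we compute the composition multiplicity exactly. It takes one of two consecutive values, according to whether the marked edges lie in equally many Eulerian subgraphs. It follows that, unless the counting hierarchy collapses, the irreducible characters of $\fq(n)$ of integer or of half-integer weights are not given by the canonical basis of any explicit bar involution, nor by any signed counting formula. We also realise every Diophantine equation as the condition for a piecewise linear family of multiplicities to be even.
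\end{abstract}

\maketitle

\section{Introduction}
Kazhdan--Lusztig theory computes irreducible characters from very little data. One writes down a bar involution on a space with a standard basis, solves a triangular recursion, and evaluates the resulting canonical basis at $1$. A main reason for seeking canonical bases in the super setting is the hope that they control simple modules in the same way.

For $\mathfrak{gl}_{m|n}$ this hope has been well rewarded. Du and Gu \cite{DG} constructed canonical bases for the two halves of the quantum supergroup and related them to simple polynomial modules. Brundan's conjecture \cite{Br1}, which expresses the irreducible characters in the category $\sO$ by a canonical basis of a tensor space, was proved by Cheng--Lam--Wang \cite{CLW} and by Brundan--Losev--Webster \cite{BLW}. Bao and Wang \cite{BW} found an orthosymplectic analogue.

The other super analogue of $\mathfrak{gl}_n$ is the queer Lie superalgebra $\fq(n)$. Brundan \cite{Br2} described its finite dimensional characters of integer weights by a canonical basis of type $B$, and conjectured a similar description for the category $\sO$. Cheng--Kwon--Wang \cite{CKW} proposed type $C$ for half-integer weights and type $A$ for the remaining blocks. The type $A$ conjecture is a theorem of Brundan and Davidson \cite{BD1}. In types $B$ and $C$, however, Tsuchioka found that the canonical bases lack the expected positivity; see the introduction of \cite{BD2}. Categorical actions on these blocks have been studied since \cite{BD2,BS}, but no corrected Kazhdan--Lusztig theory has been found.

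In this paper we show that, under a standard hypothesis from complexity theory, there is none to be found. The basic result, Theorem \ref{main}, is unconditional. Given a suitable directed graph $\Ga$ with two marked edges, we write down weights $\mu,\nu$, either both integer or both half-integer, and an even number $\chi(\Ga)$ such that
\[
[M(\mu):L(\nu)]=\begin{cases}\chi(\Ga),&\text{if the marked edges lie in equally many Eulerian subgraphs};\\ \chi(\Ga)-1,&\text{otherwise}.\end{cases}
\]
Thus a single multiplicity, in characteristic zero, tests two unrelated counting problems for equality. In particular, the multiplicities detect the solutions of arbitrary Diophantine equations (Corollary \ref{dioph}). On the other hand, the coefficients of a canonical basis are signed counts of chains. We prove in Theorem \ref{nogo} that, if the multiplicities for $\fq(n)$ were signed counts of any efficiently recognisable objects, then the counting hierarchy would collapse. This applies at once to every explicit choice of bar involution.

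The source of the phenomenon is one sign. We show in Theorem \ref{product} that a certain translation functor turns the canonical map from a Verma module to its dual into multiplication by a product of linear forms. With one exception these reduce to sums $h+h'$, as they do for $\mathfrak{gl}_n$. An atypical root of $\fq(n)$ supplies a difference $h-h'$, and the product can then vanish by accident.

Several ideas are borrowed. Hiding an integer in a $1\times1$ intersection form is the method of Williamson \cite{Wi}, who used it to produce torsion; here the integer can be zero. The functor is the queer Arakawa--Suzuki functor of Hill--Kujawa--Sussan \cite{HKS}, and we compute with Nazarov's intertwiners \cite{Na}. Diagrams with crossings and contacts come from the theory of subword complexes \cite{KM,PP}, and the link between products of linear forms and Eulerian subgraphs is that of Alon and Tarsi \cite{AT}. Excluding a formula through the complexity of a vanishing problem follows Ikenmeyer--Pak--Panova \cite{IPP}, who treated positive formulas for symmetric group characters.

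The plan is the following. The translation functors are recalled in \S2. The weights $\mu,\nu$ are constructed in \S3, and the functor adapted to them in \S4. The product formula is proved in \S5 and the multiplicity formula in \S6. Examples occupy \S7, and \S8 contains the application to canonical bases.

Throughout, we fix $\om\in\{\frac12,1\}$, and weights lie in $(\om+\ZZ)^n$. They are ordered by dominance: $\eta\leq\eta'$ if all partial sums of $\eta'-\eta$ are nonnegative and the total sum is zero. The symmetric group $\fS_n$ has simple transpositions $s_k$ and Bruhat order $\leq$, and it acts by $(y\eta)_{y(k)}=\eta_k$.

\section{Translation functors and the affine Sergeev superalgebra}
Let $\fg=\fq(n)=\fn^-\oplus\fh\oplus\fn^+$ over $\CC$, with $n$ even. For a weight $\eta$, let $C(\eta)$ be the simple $\fh$-supermodule of weight $\eta$. Induction and coinduction give the Verma module $M(\eta)$ and the dual Verma module $M^\vee(\eta)$. The image of the canonical map $M(\eta)\to M^\vee(\eta)$ is the simple module $L(\eta)$. We do not distinguish parity shifts in multiplicities, and $\Hom$ includes odd maps. If no entry of $\eta$ is zero, then $\dim C(\eta)=2^{n/2}$ and $\End L(\eta)=\CC$.

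Let $S=\CC[[t_1,\ldots,t_n]]$, with maximal ideal $\fm$ and fraction field $K$, and put $t=(t_1,\dots,t_n)$. Let $\sO_S$ be the category of $\fg\otimes S$-supermodules which are direct sums of finitely generated $S$-modules of weights $\eta+t$, with $\eta$ bounded above by a finite set of weights. It contains the modules above. If $\mu$ has no zero entry, then each $\mu_a+t_a$ has a square root in $S$, so $C(\mu)$ deforms. We obtain a map $M_S(\mu)\to M_S^\vee(\mu)$ in $\sO_S$ which reduces modulo $\fm$ to the canonical map.

By Sergeev's description of the centre \cite{Se}, if $\la_a+\la_b\neq0$ for all $a,b$, then only the permutations of $\la$ have the same central character as $\la$. In particular, $M_S(\mu)\to M_S^\vee(\mu)$ is an isomorphism over $K$.

Let $V=V_1\oplus\cdots\oplus V_n$ be the natural module, where $V_a$ has weight $\epsilon_a$ and dimension $2$. Fix $d$ and a weight $\la$ with $\la_1\geq\cdots\geq\la_n>0$. For $M\in\sO_S$, take the summand of $M\otimes V^{\otimes d}$ belonging to the central character of $\la$, and let $\FF M$ be its $(\la+t)$-weight space. The functor $\FF$ is exact and commutes with reduction modulo $\fm$. No weight of the summand is higher than $\la+t$, so
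\begin{equation}\label{F}
\FF M\cong H^0(\fn^+,M\otimes V^{\otimes d})_{\la+t}\cong H_0(\fn^-,M\otimes V^{\otimes d})_{\la+t}.
\end{equation}

The affine Sergeev superalgebra acts on $M\otimes V^{\otimes d}$ by natural endomorphisms \cite{HKS}; see also \cite{BD1,BD2}. We need the signed flips $\sfs_1,\dots,\sfs_{d-1}$, which generate $\fS_d$, and the commuting squares $x_1^2,\ldots,x_d^2$ of the polynomial generators. The following two facts are standard; the second is due to Nazarov \cite{Na} (see \cite[Ch.~14]{Kl}).
\begin{itemize}
\item[(H1)] The operator $x_k$ is induced by the operator $x_1$ on $(M\otimes V^{\otimes k-1})\otimes V$. If $M$ is a Verma or dual Verma module of highest weight $\eta$, then $x_1^2$ acts by $\eta_a(\eta_a+1)$ on the section of $M\otimes V$ of highest weight $\eta+\epsilon_a$.
\item[(H2)] Wherever $x_k^2-x_{k+1}^2$ is invertible, $\sfs_k$ is the sum of an operator commuting with all $x_j^2$ and an operator $\phi_k$ such that
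\[
\phi_kx_j^2=x_{\sfs_k(j)}^2\phi_k,\qquad \phi_k^2=1-\frac{2(x_k^2+x_{k+1}^2)}{(x_k^2-x_{k+1}^2)^2}.
\]
\end{itemize}

We regard a weight as a list of the \emph{heights} of $n$ \emph{particles}. A \emph{path} from $\eta$ is a sequence $p=(p_1,\ldots,p_d)$ with $\eta+\epsilon_{p_1}+\cdots+\epsilon_{p_d}=\la$. Its $k$th step raises the particle $p_k$ from some height $c_k$ to $c_k+1$. We call $c_k$ the \emph{content} and $c_k(c_k+1)$ the \emph{residue} of the step. Distinct contents $c,c'$ have the same residue exactly when $c+c'=-1$. Put
\[
\TT_p=C(\eta)\otimes V_{p_1}\otimes\cdots\otimes V_{p_d}.
\]

\begin{lemma}\label{triangular}
Both $\FF M(\eta)$ and $\FF M^\vee(\eta)$ are isomorphic, as $\fS_d$-modules, to the sum of the $\TT_p$ over all paths from $\eta$. The $x_k^2$ are block triangular for the lexicographic order on paths, with scalar diagonal blocks $c_k(c_k+1)$. The first path gives an invariant subspace of $\FF M(\eta)$ and a quotient of $\FF M^\vee(\eta)$. The same holds over $S$, with $c_k+t_{p_k}$ in place of $c_k$.
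\end{lemma}
\begin{proof}
Use $H_0$ in \eqref{F} for the Verma module and $H^0$ for its dual. The module $M(\eta)\otimes V$ is filtered by the submodules generated by $C(\eta)\otimes(V_1+\cdots+V_a)$, and every endomorphism preserves this filtration. Iterate and apply (H1). The other cases are proved in the same way, the filtration being reversed for dual Verma modules.
\end{proof}

For a sequence of residues $\bsi$, let $e(\bsi)$ be the projection onto the summand $\FF_\bsi M$ of $\FF M$ on which each $x_k^2-i_k$ is nilpotent modulo $\fm$. Lemma \ref{triangular} gives
\begin{equation}\label{count}
\dim\FF_\bsi M(\eta)=2^d\dim C(\eta)\cdot\#\{\text{paths from $\eta$ with residues }\bsi\}.
\end{equation}
By \eqref{F}, the functor $\FF$ is represented by $\big(U(\fg)\otimes_{U(\fh_{\bar0}\oplus\fn^+)}S_{\la+t}\big)\otimes (V^*)^{\otimes d}$. Hence $\FF_\bsi$ is represented by a projective module $Q_S$, and the finite $S$-algebra $\End Q_S=\FF_\bsi Q_S$ reduces to $\End Q$, where $Q=Q_S/\fm Q_S$.

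\section{Wiring diagrams and the weights attached to a graph}
Graphs are finite and directed, without loops; multiple edges are allowed. A set of edges is \emph{Eulerian} if it contains as many edges entering as leaving each vertex.

\begin{definition}
An \emph{admissible graph} is a strongly connected graph $\Ga$ with two marked vertices $v_+,v_-$ of in-degree $2$, which are joined by exactly two edges, $e_+\colon v_-\to v_+$ and $e_-\colon v_+\to v_-$. We also require the total number of vertices and edges to be even. Put
\[
N(\Ga)=\#\{\text{Eulerian sets containing }e_+\}-\#\{\text{Eulerian sets containing }e_-\}.
\]
\end{definition}

Call the edges other than $e_\pm$ \emph{ordinary}. Subdivide each ordinary edge $e$, with ends $v,v'$, by two new vertices $(v,e)$ and $(v',e)$, called \emph{half-edges}. The resulting graph $\tilde\Ga$ is strongly connected, and its Eulerian sets correspond to those of $\Ga$. Let $J$ be its vertex set and let $\delta_j$ be the in-degree of $j\in J$. Define the even numbers
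\[
n=\sum_{j\in J}(\delta_j+1),\qquad \chi(\Ga)=\prod_{j\in J}(\delta_j+1).
\]

Number the vertices of $\Ga$ so that $v_+,v_-$ come last, in this order. Number the ordinary edges so that those at $v_+$ come last. The \emph{row} of $v$ consists of $v$ and the half-edges $(v,e)$. We list $J$ from top to bottom in two ways.
\begin{itemize}
\item The \emph{initial} list consists of the rows, in the order of the $v$. Within a row, the $(v,e)$ appear with $e$ decreasing. The vertex $v$ comes first in its row, except that $v_-$ comes last.
\item The \emph{final} list consists of the vertices $v\neq v_\pm$, then the $(v,e)$ with $e$ not incident to $v_+$, then $v_+$ and $v_-$, and then the remaining $(v,e)$. Half-edges are ordered by increasing $e$, and then by $v$.
\end{itemize}
We pass from the first list to the second in three rounds.
\begin{itemize}
\item[(i)] In each row, record a \emph{contact} between $v$ and the adjacent half-edge of the row. Move this half-edge past those of the row which have had no contact yet, and repeat. This reverses the half-edges of the row.
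\item[(ii)] Reach the final list by a shortest sequence of swaps of neighbours.
\item[(iii)] Record a contact between the two half-edges of each ordinary edge.
\end{itemize}
The contacts correspond to the edges of $\tilde\Ga$ other than $e_\pm$. A pair swapped in (i) is then in its final order. A pair with a contact has the same order in both lists and is not swapped in (i). So each pair is involved in at most one swap or contact, and the pair $v_+,v_-$ in none.

Now replace each $j\in J$ by a \emph{bundle} of $\delta_j+1$ particles. Number the particles $1,\ldots,n$ from the top of the initial list, and call the $n$ places in a list \emph{slots}. Let $W\subset\fS_n$ be the Young subgroup preserving the bundles, with longest element $w_W$. A swap of bundles becomes a shortest sequence of \emph{crossings} of adjacent particles. A contact takes place between the bottom particle of the upper bundle and the top particle of the lower one.

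Writing $s_k$ for a crossing or contact in the slots $k,k+1$, we obtain a word $(s_{k_1},\ldots,s_{k_r})$. At the end, the bundles $v_+$ and $v_-$ fill six slots $m+1,\ldots,m+6$, which we call \emph{central}. We add a last contact between these two bundles and put
\[
\underline s=(s_{k_1},\ldots,s_{k_r},s_{m+3}).
\]
By construction:
\begin{equation}\label{once}
\text{two particles meet at most once in $\underline s$, and never if they are in one bundle.}
\end{equation}

Let $g$ be the product of the crossing letters, so that $g(k)$ is the particle which ends in slot $k$. Let $z=(z_1\geq\cdots\geq z_n)$ be constant on the bundles of the final list, with the following values: $\pm\om$ on $v_\pm$; $\om+40i$ on the $i$th bundle above $v_+$; and $-\om+20-40i$ on the $i$th bundle below $v_-$. Our weights are
\begin{equation}\label{weights}
\mu=gz,\qquad \nu=y^*s_{m+3}z,\qquad\text{where }y^*=w_Ws_{k_1}\cdots s_{k_r}.
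\end{equation}
The stabiliser of $\mu$ is $W$. If $\theta_1,\ldots,\theta_l$ are the transpositions of the particles in the successive contacts, the last contact excluded, then
\begin{equation}\label{ystar}
y^*=w_W\theta_1\cdots\theta_l\,g.
\end{equation}

\begin{lemma}\label{subword}
\begin{itemize}
\item[(1)] The crossings form the only subword of $\underline s$ with product in $Wg$.
\item[(2)] A reduced word for $w_W$ followed by $\underline s$ is reduced.
\item[(3)] The numbers $y^*(m+1),\ldots,y^*(m+6)$ have the relative order $2,1,3,4,6,5$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Consider any word of crossings and contacts in which two particles meet at most once, and let $g$ be the product of its crossings. We prove two statements by induction on the length.
\begin{itemize}
\item[(a)] No other subword has product $g$.
\item[(b)] If $s$ is simple, $sg>g$, and some subword has product $\geq sg$, then $s$ is the transposition of a contact.
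\end{itemize}
Statement (a) implies (b). Indeed, there is then a reduced subword for $sg$, and deleting one letter from it gives a subword for $g$, which must consist of the crossings.

For (a), a second subword for $g$ must differ from the first at the initial letter $s$, by induction. Let $g'$ be the product of the crossings in the rest of the word. Then the rest has a subword with product $sg'$. The two particles meeting at the initial letter do not meet again, so $sg'>g'$, and (b) for the rest of the word gives a contradiction.

In our case $g$ is shortest in $Wg$, by \eqref{once}. A subword with product $ug$, where $1\neq u\in W$, has product $\geq sg>g$ for some simple $s\in W$. This contradicts (b) and \eqref{once}.

(2) By (1), the word has only one subword with product $w_Wg$. The fibre of its Bott--Samelson map over $w_Wg$ is therefore a projective variety with a single torus fixed point, that is, a point. So the map is generically finite, and the word is reduced.

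(3) Use \eqref{ystar}. The upper two particles of $v_+$ and the lower two of $v_-$ have no contacts. The product $\theta_1\cdots\theta_l$ sends the remaining particle of $v_\pm$ to its last partner in round (i), which belongs to a half-edge of the same row. The initial list ends with $v_+$, its half-edges, the half-edges of $v_-$, and $v_-$. This gives the stated order.
\end{proof}

\section{Paths and a rigidity property}
We now turn the word $\underline s$ into a path from $\mu$. It is convenient to read paths backwards, as \emph{descents} from $\la$; a step down from $c+1$ to $c$ has content $c$.

Put $H=\om+r+30n$, and let $\la_a=H-a_0$, where $a_0$ is the first particle in the bundle of $a$. The following descent from $\la$ ends at $\mu$.
\begin{itemize}
\item[(A)] For $a=n,\ldots,1$, lower the particle $a$ to the height $H-a$. The slots now correspond to $n$ consecutive heights.
\item[(B)] For each letter $s_k$ of $(s_{k_1},\ldots,s_{k_r})$, make the following single steps. Lower the particle in slot $k$, so that it joins the one in slot $k+1$. Lower the particles in the slots $n,\ldots,k+2$. Lower one of the two joined particles: the former for a crossing, the latter for a contact. Lower the particles in the slots $k-1,\ldots,1$. All slots are now one unit lower.
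\item[(C)] For $k=n,\ldots,1$, lower the particle in slot $k$ to the height $z_k$; we call this its \emph{run}. There is one exception. The particle in slot $m+4$ halts at $\om$, and makes its last $2\om$ steps just after the particle in slot $m+3$ has reached $\om$.
\end{itemize}
Let $p$ be the corresponding path from $\mu$, let $d$ be its length, and let $\bsi$ be its residue sequence. Let $q$ be the weakly increasing rearrangement of $p$, with residue sequence $\bsj$. In the descent for $q$, the particles $n,\ldots,1$ make their whole journeys one after another. The group $W$ acts on paths from $\mu$ by renaming the particles, and it preserves residues.

Another descent with the same residues may replace a step of content $c$ by a \emph{mirror step}, of content $-1-c$. Most mirror steps are excluded by the following observation.
\begin{itemize}
\item[($*$)] Suppose that a running particle is at the height $1-h$, and that a particle resting at $h<0$ moves in its place. The next step of the run, if there is one, requires a particle at $-h$ or at $h+1$. If there is no such particle, the descent cannot be continued.
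\end{itemize}

\begin{lemma}\label{descents}
Take any descent from $\la$ with residues $\bsi$. Let $y(k)$ be the particle in slot $k$ after stage {\rm(B)}, and let $h_k$ be its final height.
\begin{itemize}
\item[(1)] Stages {\rm(A)} and {\rm(B)} amount to the choice of $u\in W$ and of a subword of $(s_{k_1},\ldots,s_{k_r})$, and $y$ is their product. In particular, $y\leq y^*$.
\item[(2)] There is no mirror step before the run of slot $m+4$, and $h_k=z_k$ for all noncentral $k$.
\item[(3)] The central $h_k$ have sum zero and absolute values at most $5$. Moreover,
\[
h_{m+1},h_{m+2}\geq\om,\qquad h_{m+1}+h_{m+2}+h_{m+3}\geq\om,\qquad h_{m+5},h_{m+6}\leq-\om.
\]
\end{itemize}
\end{lemma}
\begin{proof}
In (A) and (B) all heights are large and positive. So there are no mirror steps, and the only choices are between particles of equal height. With Lemma \ref{subword}(2), this gives (1).

In (C), no particle can move before its own run. The runs of the slots $k\geq m+5$ are forced, by ($*$) and the spacing of $z$. Hence $h_{m+5},h_{m+6}\leq-\om$.

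Consider the next four runs. Suppose that, at the start of one of them, the central particles which have already descended have heights of absolute value at most $R\leq4$. The steps of content $>R$ are forced by ($*$), so the running particle reaches $R+1$. The other steps can only move central particles, and they leave all six, once descended, in $[-R-1,R+1]$. Starting with $R=\om$, we obtain the bound $5$. The runs of the slots $k\leq m$ have contents $>40$ and are again forced by ($*$). This proves (2), and the central $h_k$ have sum zero because the total number of steps is fixed.

After the run of slot $m+2$ has begun, no step has the residue of the content $\om-1$. So $h_{m+1},h_{m+2}\geq\om$. Finally, the particles in the slots $m+1,m+2,m+3$ can use only the steps of their own three runs and the $2\om$ postponed steps. Their final heights therefore have sum at least $3\om-2\om$.
\end{proof}

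\begin{proposition}\label{rigid}
\begin{itemize}
\item[(1)] The paths from $\mu$ with residues $\bsi$ are the $wp$, $w\in W$.
\item[(2)] The paths from $\mu$ with residues $\bsj$ are the $wq$, $w\in W$. There is no path with residues $\bsj$ from any $\eta<\mu$.
\item[(3)] There are at least $\prod_j\delta_j!$ paths from $\nu$ with residues $\bsi$. There is none from any $\eta<\nu$.
\end{itemize}
\end{proposition}
\begin{proof}
(1) The end points determine the number of steps of each content. From the run of slot $m+4$ onwards, $p$ has no content $<-\om$. By Lemma \ref{descents}(2), the same is true of our descent. When $\om=1$, the remaining step of content $0$ must precede the one of content $-1$. So the descent has the same contents as $p$. The only choice in (C) is which of the two particles at the height $\om$ continues, and this corresponds to the last letter of $\underline s$. Now apply Lemma \ref{subword}(1).

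(2) Let a descent with residues $\bsj$ end at $\eta\leq\mu$, and let $a$ be the first particle of a bundle. The particles $b<a$ are too high to take any of the steps which $q$ assigns to the particles $b\geq a$. Hence $\sum_{b\geq a}\eta_b\leq\sum_{b\geq a}\mu_b$, and dominance forces equality. So each bundle takes exactly the steps assigned to it by $q$. Within a bundle, each journey begins with the choice of a particle which has not yet moved, and is then forced by ($*$).

(3) In the bundle of a vertex $v$ of $\Ga$ there are $\delta_v$ particles without contacts. Let $u'\in W$ permute only such particles. Choose $u=w_Wu'$ and the whole word $\underline s$. By \eqref{ystar}, the resulting descent ends at $\nu$. As $\delta_j=1$ for half-edges, this gives $\prod_j\delta_j!$ paths.

Now let a descent with residues $\bsi$ end at $\eta\leq\nu$. Let $z^0$ be $z$ with its central entries replaced by $0$. It is weakly decreasing, and distinct entries differ by at least $20$. Since $y\leq y^*$, the difference $yz^0-y^*z^0$ is a sum of positive roots with coefficients at least $20$. The partial sums of $\eta-yz^0$ are at least $-15$, by Lemma \ref{descents}, and those of $\nu-y^*z^0$ are at most $3$. Hence $yz^0=y^*z^0$.

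Thus $y$ and $y^*$ lie in the same coset of the stabiliser of $z^0$. Within this coset, $y\leq y^*$ implies the same inequality for their relative orders on the central slots. By Lemma \ref{subword}(3),
\[
y(m+1),\,y(m+2)<y(m+3)<y(m+4)<y(m+5),\,y(m+6).
\]
On these six particles, taken in increasing order, the first five partial sums of $\nu$ are $\om,2\om,\om,2\om,\om$. Those of $\eta$ are at least as large, by Lemma \ref{descents}(3). Elsewhere $\eta$ and $\nu$ agree. So $\eta\geq\nu$, and $\eta=\nu$.
\end{proof}

Note that $\nu\neq\mu$, since the paths constructed in (3) are not of the form $wp$.

\section{A product formula}
Let $\sA$ be the quotient of $S[\xi_1,\ldots,\xi_n]$ by the relations $f(\xi)=f(t)$, for $W$-invariant polynomials $f$. It is free of rank $|W|$ over $S$, and $\sA/\fm\sA$ is the coinvariant algebra of $W$. Let $a_+$ be the bottom particle of $v_+$ and $a_-$ the top particle of $v_-$. Put
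\begin{equation}\label{Phi}
\Phi=(\xi_{a_+}+\xi_{a_-})\prod_{a<b}(\xi_a-\xi_b)\in\sA,
\end{equation}
where the product is over the pairs having a contact in $\underline s$, including $(a_+,a_-)$.

\begin{theorem}\label{product}
The map of $S$-modules $\FF_\bsi M_S(\mu)\to\FF_\bsi M_S^\vee(\mu)$ is isomorphic to multiplication by $\Phi$ on a free $\sA$-module of rank $2^{d+n/2}$.
\end{theorem}

We need some notation for the proof. Both $\FF M_S(\mu)$ and $\FF M_S^\vee(\mu)$ are lattices in one $K$-vector space. By Lemma \ref{triangular}, this space is the direct sum of joint eigenspaces $E_{p'}$ of the $x_k^2$, one for each path $p'$ from $\mu$, and the $x_k^2-x_{k+1}^2$ are invertible on it. By (H2),
\begin{equation}\label{flip}
\sfs_kE_{p'}\subset E_{p'}+E_{\sfs_kp'},\quad\text{and the off-diagonal component of $\sfs_k$ is }\phi_k.
\end{equation}

Suppose that the last step of the particle $a$ in $p$ is the $k$th. Its content is $c=\la_a-1$. Define $\xi_a$ on $\FF_\bsi$ as the power series in $x_k^2-c(c+1)$, without constant term, for which $(c+\xi_a)(c+\xi_a+1)=x_k^2$. Define $\xi_a$ on $\FF_\bsj$ in the same way, using $q$. Then $\xi_a$ acts by $t_{w(a)}$ on $E_{wp}$ and on $E_{wq}$. By Proposition \ref{rigid}, the algebra $\sA$ acts on the $\bsi$- and $\bsj$-parts of both lattices. All four have rank $2^{d+n/2}|W|$ over $S$.

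For a path $p'$, let $\inv(p')$ be the number of pairs $k<k'$ with $p'_k>p'_{k'}$. Let $\sigma'\in\fS_d$ be the shortest permutation with $\sigma'q=p'$; it has length $\inv(p')$. Apply the $\phi_k$ along a reduced word for $\sigma'$, and then along the reversed word. On $E_{wq}$ the result is a product of values of $\phi_k^2$, one for each inversion. Let $\Phi_{ab}(\xi_a,\xi_b)$ be the contribution of the particles $a<b$.

\begin{lemma}\label{orders}
Up to a unit of $\CC[[\xi_a,\xi_b]]$, we have $\Phi_{ab}=(\xi_a-\xi_b)^{i}(\xi_a+\xi_b)^{i'}$, where
\begin{align*}
i&=-\delta_{\mu_a,\mu_b}+\#\{\text{steps of $a$ up from }h\}-\#\{\text{steps of $a$ up to }h\},\\
i'&=\delta_{\mu_a,-\mu_b}-\#\{\text{steps of $a$ up from }-h\}+\#\{\text{steps of $a$ up to }-h\}.
\end{align*}
Here $h$ denotes the height of $b$ in $p'$ at the time of the step.
\end{lemma}
\begin{proof}
Put $\rho(c,h)=(c+\xi_a-h-\xi_b)/(c+\xi_a+h+\xi_b)$. For a step of $a$ of content $c$ and a step of $b$ of content $c'$, the formula in (H2) becomes
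\[
\Big(1-\frac1{(c-c'+\xi_a-\xi_b)^2}\Big)\Big(1-\frac1{(c+c'+1+\xi_a+\xi_b)^2}\Big)=\frac{\rho(c,c'+1)\,\rho(c+1,c')}{\rho(c+1,c'+1)\,\rho(c,c')}.
\]
The product over the inversions telescopes to
\[
\Phi_{ab}=\frac{\rho(\la_a,\mu_b)}{\rho(\mu_a,\mu_b)}\prod_{\text{steps of }a}\frac{\rho(c,h)}{\rho(c+1,h)}.
\]
Since $\la_a>|\mu_b|$, the assertion follows.
\end{proof}

\begin{lemma}\label{free}
The $\sA$-module $\FF_\bsj M_S(\mu)$ is free, and it maps isomorphically onto $\FF_\bsj M_S^\vee(\mu)$.
\end{lemma}
\begin{proof}
The kernel and cokernel of $M(\mu)\to M^\vee(\mu)$ have composition factors $L(\eta)$ with $\eta<\mu$. These are killed by $\FF_\bsj$, by \eqref{count} and Proposition \ref{rigid}(2). The second assertion now follows from Nakayama's lemma.

Let $a,a+1$ lie in one bundle. Their steps form two adjacent blocks of equal length in $q$. Let $\tau_a$ be the permutation exchanging these blocks, multiplied on both sides by $e(\bsj)$. By \eqref{flip}, it maps $E_{wq}$ to $E_{wq}+E_{ws_aq}$, and its off-diagonal part $\tau_a'$ is the full product of the $\phi_k$. Apply Lemma \ref{orders} to the path $s_aq$. We get $i=-2$ and $i'=0$, so $(\tau'_a)^2$ is a unit times $(\xi_a-\xi_{a+1})^{-2}$. Hence
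\[
\varsigma_a:=\xi_a\tau_a-\tau_a\xi_a=(\xi_a-\xi_{a+1})\tau_a'
\]
is an automorphism of $\FF_\bsj M_S(\mu)$. For a polynomial $f(\xi)$ we have
\[
f\tau_a=\tau_af+\varsigma_a\,\partial_a(f),\qquad\text{where }\partial_a(f)=\frac{f-s_af}{\xi_a-\xi_{a+1}}.
\]

Take a reduced word $s_{a_1}\cdots s_{a_l}$ for $w_W$, and a homogeneous $f$ of degree $l$ with $\partial_{a_l}\cdots\partial_{a_1}f=1$. It spans the socle of the self-injective local algebra $\sA/\fm\sA$. If $v\in\FF_\bsj M(\mu)$ is killed by all $\xi_a$, then
\[
f\tau_{a_1}\cdots\tau_{a_l}v=\varsigma_{a_1}\cdots\varsigma_{a_l}v.
\]
So the rank of $f$ on $\FF_\bsj M(\mu)$ is at least the dimension of the socle of this module. A maximal free summand therefore contains the socle, and the module is free. Comparing ranks over $S$ shows that $\FF_\bsj M_S(\mu)$ is free over $\sA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
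Let $\sigma\in\fS_d$ be shortest with $\sigma q=p$, and put
\[
\alpha=e(\bsi)\sigma e(\bsj),\qquad\beta=e(\bsj)\sigma^{-1}e(\bsi).
\]
If $a<b$ are in one bundle, then $a$ is never below $b$ in $p$. So the $k$th step of $a$ precedes the $k$th step of $b$, and fewer than half of their pairs of steps are inversions. It follows that $\inv(wp)>\inv(p)$ for $1\neq w\in W$. Thus, for $w\neq w'$, more than $\inv(p)$ flips are needed to pass from $wq$ to $w'p$. By \eqref{flip} and Proposition \ref{rigid}, $\alpha$ maps $E_{wq}$ to $E_{wp}$ and $\beta$ maps $E_{wp}$ to $E_{wq}$, each by a full product of the $\phi_k$. Hence both are $\sA$-linear, and $\beta\alpha=\prod_{a<b}\Phi_{ab}$, computed for the path $p$.

We evaluate this by Lemma \ref{orders}. Two particles have equal heights only at a crossing or a contact, or at the two ends of the path if they lie in one bundle. A crossing gives $i=1-1=0$, and a contact gives $i=1$. Two particles of one bundle give $i=-1+1=0$.

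Next, the sum of the heights of $a$ and $b$ increases along the path. If $\mu_a+\mu_b>0$, then $i'=0$. If $\mu_a+\mu_b<0$, the steps bringing this sum to zero and away from zero belong to one run, so again $i'=0$. If $\mu_a+\mu_b=0$, then $a$ is in $v_+$ and $b$ is in $v_-$. In this case $i'=0$ if $a$ rises first, and $i'=1$ if $b$ rises first. By (C), the latter happens only for $(a_+,a_-)$. Therefore $\beta\alpha$ is a unit times $\Phi$.

By Lemma \ref{free}, it remains to show that
\[
\alpha\colon\FF_\bsj M_S(\mu)\to\FF_\bsi M_S(\mu)\quad\text{and}\quad\beta\colon\FF_\bsi M_S^\vee(\mu)\to\FF_\bsj M_S^\vee(\mu)
\]
are isomorphisms. The ranks agree, and we may work modulo $\fm$. The path $q$ is lexicographically first. By Lemmas \ref{triangular} and \ref{free} and a dimension count, $\TT_q$ is the socle of the $\sA$-module $\FF_\bsj M(\mu)$ and the head of $\FF_\bsj M^\vee(\mu)$. Now $\sigma$ maps $\TT_q$ isomorphically onto $\TT_p$, and the diagonal block of $e(\bsi)$ at $\TT_p$ is the identity. So $\alpha$ is injective on the socle, and $\beta$ maps onto the head. Hence $\alpha$ is injective and $\beta$ is surjective.
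\end{proof}

\section{The multiplicity formula}
For $j\in J$ other than $v_-$, let $h_j=\xi_a$, where $a$ is the bottom particle of the bundle $j$. Put $h_{v_-}=-\xi_{a_-}$. Let $\sB\subset\sA$ be the $S$-subalgebra generated by the $h_j$. Then $\sA$ is free over $\sB$ of rank $\prod_j\delta_j!$, and
\[
B:=\sB/\fm\sB=\CC[h_j\mid j\in J]/(h_j^{\delta_j+1}).
\]
This graded algebra has dimension $\chi(\Ga)$. Its top degree $\delta=\sum_j\delta_j$ is the number of edges of $\tilde\Ga$.

If $\{a,a+1\}$ is the bundle of a half-edge $j$, then $\xi_a=t_a+t_{a+1}-h_j$. Hence $\Phi\in\sB$, and its image in $B$ is
\begin{equation}\label{N}
(h_{v_+}^2-h_{v_-}^2)\prod_{j\to j'}(h_j+h_{j'})=N(\Ga)\prod_{j\in J}h_j^{\delta_j},
\end{equation}
where the first product is over the edges of $\tilde\Ga$ other than $e_\pm$. To see the equality, read a choice of one term from each factor as an orientation of $\tilde\Ga$, in which the two marked edges point the same way. It contributes exactly when the in-degrees are the $\delta_j$, that is, when the reversed edges form an Eulerian set. This set contains just one of $e_\pm$. We get $-N(\Ga)$ or $N(\Ga)$ according to the order in which the two squares are written. Only the vanishing of $N(\Ga)$ matters, and \eqref{N} is to be read up to this overall sign.

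The next lemma is where strong connectivity is used.

\begin{lemma}\label{small}
Let $U$ be a finite dimensional complex vector space. Let $T$ be an $S$-linear endomorphism of $\sB\otimes U$ which preserves $\Phi\sB\otimes U$. Then the reduction of $T$ preserves each $B^{\geq i}\otimes U$. There are $T_0,T_1\in\End U$ such that it acts on the graded piece $B^i\otimes U$ by $1\otimes T_0$ for $i<\delta$, and by $1\otimes(T_0+N(\Ga)T_1)$ for $i=\delta$.
\end{lemma}
\begin{proof}
By taking matrix entries and homogeneous components in $\xi,t$, we may assume that $U=\CC$ and that $T$ is homogeneous.

An element of $\sB$ is determined by its values at the \emph{points} $o=(o_j)_{j\in J}$, where $o_j$ is a particle in the bundle $j$. Here $h_j$ takes the value $t_{o_j}$, or $-t_{o_j}$ if $j=v_-$. By Lagrange interpolation,
\[
\int b=\sum_o\frac{b(o)}{\varepsilon(o)},\qquad\varepsilon(o)=\prod_{j\in J}\ \prod_{a\in j,\,a\neq o_j}(t_{o_j}-t_a),
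\]
is an $S$-valued trace on $\sB$ giving a perfect pairing. So there is $\kappa\in\sB\otimes_S\sB$, of degree $\deg T+\delta$, with
\[
(Tb)(o)=\sum_{o'}\kappa(o,o')\,b(o')/\varepsilon(o').
\]

Let $Z(o,o')=\{j\mid o_j\neq o'_j\}$. Choose $(o,o')$ with $\kappa(o,o')\neq0$ and $Z=Z(o,o')$ maximal. Since $T\Phi=\Phi T'$ for some $T'$, the polynomial $\Phi(o)$ divides $\kappa(o,o')\Phi(o')$. The linear factors of $\Phi(o)$ are pairwise coprime and correspond to the edges of $\tilde\Ga$. Those whose edge meets $Z$ do not divide $\Phi(o')$, so they divide $\kappa(o,o')$.

Also, if $j\notin Z$, then replacing $o'_j$ by another particle $a$ of the bundle makes $\kappa$ vanish, by maximality. So $t_{o'_j}-t_a$ divides $\kappa(o,o')$. Counting all these factors, we get
\[
\deg T\ \geq\ \#\{\text{edges meeting }Z\}-\sum_{j\in Z}\delta_j\ =\ \#\{\text{edges leaving }Z\}.
\]
Hence $\deg T\geq0$. Components of positive degree act by zero on the graded pieces, so suppose that $\deg T=0$. By strong connectivity, $Z$ is then $\emptyset$ or $J$.

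For every pair with $Z(o,o')=J$, we have $\kappa(o,o')=\gamma(o,o')\Phi(o)$ with $\gamma(o,o')\in\CC$. Applying a transposition $(a\,b)\in W$ to both points does not change $\kappa(o,o')$ or $\Phi(o)$ modulo $t_a-t_b$, and $t_a-t_b$ does not divide $\Phi(o)$. As $W$ is transitive on such pairs, $\gamma$ is a constant.

The operator $T-\gamma\Phi\int$ also preserves $\Phi\sB$, and for it only $Z=\emptyset$ can occur. It therefore commutes with $\sB$ and, having degree zero, is a scalar. Finally, by \eqref{N}, the operator $\Phi\int$ acts on $B^i$ by $0$ for $i<\delta$ and by $\pm N(\Ga)$ for $i=\delta$.
\end{proof}

\begin{theorem}\label{main}
Let $\Ga$ be an admissible graph, and let $\mu,\nu\in(\om+\ZZ)^n$ be the weights \eqref{weights}. Then, for $\fq(n)$,
\[
[M(\mu):L(\nu)]=\begin{cases}\chi(\Ga),&\text{if }N(\Ga)=0;\\ \chi(\Ga)-1,&\text{if }N(\Ga)\neq0.\end{cases}
\]
\end{theorem}
\begin{proof}
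We first check that the multiplicity is not zero. Add a transcendental $\zeta$ to all entries of all weights. By \cite{BD1}, the Verma multiplicities then become those of $\mathfrak{gl}_n$, our weights being read as $\rho$-shifted weights. Lemma \ref{subword}(2) gives $g\leq y^*s_{m+3}$. So $L(\nu+\zeta)$ is a composition factor of $M(\mu+\zeta)$, by the Bernstein--Gelfand--Gelfand theorem. Each composition factor $L(\eta+\zeta)$, $\eta\in\fS_n\mu$, has a lattice over $\CC[[\zeta]]$ generated by its highest weight space. Setting $\zeta=0$ expresses $\ch M(\mu)$ as a sum of characters of highest weight modules, one of which has highest weight $\nu$. Thus $[M(\mu):L(\nu)]\neq0$.

By Theorem \ref{product}, we may identify $\FF_\bsi M_S^\vee(\mu)$ with $\sB\otimes U$ and the image of $\FF_\bsi M_S(\mu)$ with $\Phi\sB\otimes U$, where
\[
\dim U=2^{d+n/2}\prod_j\delta_j!.
\]
By exactness, $\FF_\bsi L(\mu)=\Phi B\otimes U$. By \eqref{N}, this is $B^\delta\otimes U$ if $N(\Ga)\neq0$.

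Let $Q$ be the projective module representing $\FF_\bsi$, as in \S2. Its endomorphisms lift to $Q_S$, where they act on both lattices. So Lemma \ref{small} describes their action on $\Hom(Q,M^\vee(\mu))=B\otimes U$.

By \eqref{count} and Proposition \ref{rigid}(3),
\[
\dim\Hom(Q,L(\nu))=\dim\FF_\bsi M(\nu)\geq\dim U.
\]
Since $\End L(\nu)=\CC$, the module $Q$ has at least $\dim U$ summands which are projective covers of $L(\nu)$. Let $T$ be the idempotent of one of them. Its rank on $B\otimes U$ is $[M(\mu):L(\nu)]$, and it kills $\FF_\bsi L(\mu)$ because $\nu\neq\mu$. Computing the rank on the graded pieces gives
\[
[M(\mu):L(\nu)]=\begin{cases}\chi(\Ga)\rk T_0,&\text{if }N(\Ga)=0;\\(\chi(\Ga)-1)\rk T_0,&\text{if }N(\Ga)\neq0.\end{cases}
\]
In particular, $T_0\neq0$. The various $T_0$ are orthogonal idempotents, being the actions on the quotient $B^0\otimes U$. There are at least $\dim U$ of them, so each has rank one.
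\end{proof}

\begin{remark}
The algebra $B$ is the cohomology of $\prod_j\mathbb P^{\delta_j}$, and \eqref{N} plays the part of a local intersection form, as in \cite{Wi}. The linear factors $h_j+h_{j'}$ are nef classes, and a product of such classes involves no cancellation. The factor $\xi_{a_+}+\xi_{a_-}=h_{v_+}-h_{v_-}$, which comes from the atypicality condition $\mu_a+\mu_b=0$, is not nef.
\end{remark}

\section{Examples: networks and Diophantine equations}
\begin{example}
Take a directed $4$-cycle and join two opposite vertices by $e_\pm$. Then $n=26$ and $\chi(\Ga)=9\cdot2^{10}$, while $N(\Ga)=0$ by symmetry. So the multiplicity in Theorem \ref{main} is $9216$.
\end{example}

A \emph{network} is a graph $G$ with two distinct marked vertices, the source and the sink, which becomes strongly connected when an edge is added from the sink to the source. Let $a(G)$ and $b(G)$ be the numbers of Eulerian sets of the enlarged graph which avoid and which contain the new edge, respectively. Call $r(G)=b(G)/a(G)$ the \emph{ratio} of $G$. If $G$ is acyclic, its ratio is the number of directed paths from the source to the sink.

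Given networks $G_1,G_2$, add the vertices $v_\pm$ and the edges $e_\pm$. Add edges from $v_+$ to the source of $G_1$, from the sink of $G_1$ to $v_-$, from $v_-$ to the source of $G_2$, and from the sink of $G_2$ to $v_+$. For this graph,
\[
N=b(G_1)a(G_2)-a(G_1)b(G_2).
\]
If the parity condition fails, attach a directed $2$-cycle at the source of $G_1$; this doubles $N$. We obtain an admissible graph $\Ga(G_1,G_2)$, and
\begin{equation}\label{ratio}
N(\Ga(G_1,G_2))=0\iff r(G_1)=r(G_2).
\end{equation}

Let $\eta(\bsa)$, for $\bsa\in\ZZ_{>0}^l$, be a family of weights of varying lengths. Call it \emph{piecewise linear} if the set of triples $(\bsa,k,\eta(\bsa)_k-\om)$ is defined by a finite Boolean combination of linear inequalities and congruences.

\begin{corollary}\label{dioph}
For every $F\in\ZZ[a_1,\ldots,a_l]$, one can construct piecewise linear families $\mu(\bsa),\nu(\bsa)$ such that
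\[
[M(\mu(\bsa)):L(\nu(\bsa))]\text{ is even}\iff F(\bsa)=0.
\]
In particular, no algorithm decides whether a piecewise linear family contains an even multiplicity.
\end{corollary}
\begin{proof}
Write $F=F_1-F_2$, where each $F_i$ is a nonempty sum of monomials with coefficient $1$. Let $G_i$ have one branch from the source to the sink for each monomial. The branch consists of a single edge, followed by a group of $a_k$ parallel edges for each factor $a_k$. Then $r(G_i)=F_i(\bsa)$, and Theorem \ref{main} and \eqref{ratio} give the equivalence.

Number parallel edges consecutively. The numbers of vertices and of groups of edges are bounded independently of $\bsa$. So $z$, $g$ and $w_W$ are piecewise linear. The product of the $\theta_i$ from round (i) shifts the contact particles cyclically along each row, and the product from round (iii) pairs off half-edges. These permutations are also piecewise linear. This class of maps is closed under composition and inversion, by quantifier elimination for Presburger arithmetic. By \eqref{weights} and \eqref{ystar}, the families are piecewise linear. The last assertion follows from the unsolvability of Hilbert's tenth problem \cite{Ma}.
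\end{proof}

\section{Canonical bases and irreducible characters}
An integer valued function is in $\GapP$ if it is the difference of two functions in $\#\mathsf P$. In other words, it is a signed count of objects of polynomial size, which can be recognised, together with their signs, in polynomial time. Weights will be written in unary. A language is in $\mathsf{SPP}$ if its characteristic function is in $\GapP$, and it is in $\mathsf{PP}$ if it is the set where a $\GapP$ function is positive. The \emph{counting hierarchy} is
\[
\mathsf{PP}\subset\mathsf{PP}^{\mathsf{PP}}\subset\cdots.
\]
It is generally conjectured not to collapse. We use two results of Fenner--Fortnow--Kurtz \cite{FFK}. First, $\GapP$ is closed under sums over strings of polynomial length and under products with polynomially many factors. Second, an oracle from $\mathsf{SPP}$ does not enlarge $\GapP$.

Suppose that we are given, for each $n$, a matrix $R=(R_{\eta,\eta'})$ over $\ZZ[\up,\up^{-1}]$, indexed by weights and unitriangular for the dominance order or its opposite, with $\bar RR=1$. Call this bar involution \emph{explicit} if the exponents in $R_{\eta,\eta'}$ are polynomially bounded and its coefficients form a $\GapP$ function. Its \emph{canonical basis} is the unitriangular matrix $P$ with $P=\bar PR$ and with off-diagonal entries in $\up\ZZ[\up]$.

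The bar involutions on tensor spaces used in \cite{Br1,Br2,CKW} are explicit. Indeed, up to a power of $\up$ and a reversal of the factors, each is a product of $\binom n2$ known $R$-matrices acting on two factors. The next lemma is the usual expansion over chains; compare \cite{Bre}.

\begin{lemma}\label{chains}
For an explicit bar involution, the functions $P_{\eta,\eta'}(1)$ and $P_{\eta,\eta'}(-1)$ are in $\GapP$. If the entries of a unitriangular integer matrix are in $\GapP$, then so are those of its inverse.
\end{lemma}
\begin{proof}
For $\eta\neq\eta'$, the polynomial $P_{\eta,\eta'}$ is the part of positive degree of $\sum_{\zeta\neq\eta'}\bar P_{\eta,\zeta}R_{\zeta,\eta'}$. By iteration,
\[
P_{\eta,\eta'}=\sum\up^{i_l}\prod_{k=1}^l\big(\text{coefficient of $\up^{i_{k-1}+i_k}$ in }R_{\zeta_{k-1},\zeta_k}\big).
\]
The sum is over the strict chains $\eta=\zeta_0,\ldots,\zeta_l=\eta'$ and the integers $i_1,\ldots,i_l>0$, with $i_0=0$. Chains between two weights in the dominance order have polynomial length and polynomially bounded entries. So the closure properties apply. The inverse of a unitriangular matrix is likewise an alternating sum over chains.
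\end{proof}

\begin{theorem}\label{nogo}
Consider the integer weights, or the half-integer weights, of all $\fq(n)$. Suppose that one of the following functions of $(\eta,\eta')$ is in $\GapP$:
\begin{itemize}
\item[(1)] the multiplicity $[M(\eta):L(\eta')]$;
\item[(2)] the coefficient of $\ch M(\eta')$ in $\ch L(\eta)$.
\end{itemize}
Then $\mathsf{PP}=\mathsf{SPP}$, and the whole counting hierarchy equals $\mathsf{SPP}$.

Hence, unless this collapse occurs, neither function is the value at $\up=\pm1$ of the canonical basis, or of the dual canonical basis, of an explicit bar involution.
\end{theorem}
\begin{proof}
By Lemma \ref{chains}, it suffices to prove the first assertion in case (1). The weights $\mu,\nu$ and the number $\chi(\Ga)$ are computed from $\Ga$ in polynomial time. By Theorem \ref{main}, $[M(\mu):L(\nu)]-\chi(\Ga)+1$ is the characteristic function of the condition $N(\Ga)=0$. By \eqref{ratio}, the language
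\[
\mathcal Z=\{(G_1,G_2)\mid r(G_1)=r(G_2)\}
\]
is then in $\mathsf{SPP}$.

Every positive fraction is the ratio of a network whose size is linear in its number of binary digits. Indeed, joining networks in series multiplies their ratios. Starting from a single edge, we can double the ratio of an acyclic network by appending a double edge, and add one by inserting an edge from the source to the sink. This gives all positive integers. To invert a ratio, reverse a directed path from the source to the sink and exchange these two vertices. In the enlarged graph this reverses a directed cycle through the new edge. Strong connectivity is preserved, and the symmetric difference with this cycle interchanges $a(G)$ and $b(G)$.

Let $G$ be any graph, and let $G_k$ be the subgraph formed by its first $k$ edges. Write $c(G_k)$ for the number of its Eulerian sets. If the $k$th edge lies on no directed cycle of $G_k$, then $c(G_k)=c(G_{k-1})$. Otherwise, deleting this edge from its strong component leaves a network $G_k'$, and
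\[
c(G_k)=\big(1+r(G_k')\big)\,c(G_{k-1}).
\]
A nondeterministic machine can guess each $r(G_k')$ in lowest terms, with numerator and denominator at most $2^k$, and verify the guess with the oracle $\mathcal Z$. Exactly one branch survives, and it has computed $c(G)$ in polynomial time.

The function $c$ is $\#\mathsf P$-hard. To see this, take a $0$--$1$ matrix with nonzero permanent, and permute its columns so that the diagonal entries are $1$. Form the graph with an edge $i\to i'$ for each index $i$, and an edge $i'\to j$ for each nonzero entry $(i,j)$ off the diagonal. Its Eulerian sets are counted by the permanent, which is $\#\mathsf P$-hard by Valiant's theorem \cite{Va}.

It follows that the characteristic function of any language in $\mathsf{PP}$ counts the accepting branches of a polynomial time machine with oracle $\mathcal Z$. It is therefore in $\GapP$. So $\mathsf{PP}=\mathsf{SPP}$, and $\mathsf{PP}^{\mathsf{PP}}=\mathsf{PP}^{\mathsf{SPP}}=\mathsf{PP}$.
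\end{proof}

\end{document}
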